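\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\LB}{\mathcal B}
\newcommand{\p}{\mathbf p}
\newcommand{\Nt}{\mathsf N_\tau}
\newcommand{\ar}{\mathsf{ar}}
\newcommand{\ac}{\mathsf{ac}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}

\title{Liouville heat kernel: universality and matching bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Liouville heat kernel for the class of Gaussian fields considered by Maillard, Rhodes, Vargas and Zeitouni, whose covariance is $-\log|x-y|$ plus a continuous function. For every such field and every $\gamma\in(0,2)$ we prove upper and lower bounds, uniform in the endpoints, which match up to factors $t^{o(1)}$ in front of and inside the exponential. In particular, almost surely $\p_t(x,y)=\exp(-t^{-1/(d_\gamma-1)+o(1)})$ for all $x\ne y$, where $d_\gamma$ is the dimension of Liouville quantum gravity. The exponent is thus universal in this class, although it is known not to be universal under bounded perturbations of the covariance.
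\end{abstract}

{\footnotesize
\noindent{\bf Key words or phrases:} Liouville Brownian motion, heat kernel, log-correlated fields, universality, Gaussian interpolation.

\noindent{\bf MSC 2020 subject classifications:} 35K08, 60J60, 60K37, 60G15, 60G60.}

\tableofcontents

\section{Introduction}

Let $X$ be a centered Gaussian field on the two dimensional torus $\T$, of $\sigma$-positive type in the sense of Kahane \cite{Kah}, with covariance
\begin{equation}\label{cov}
\E[X(x)X(y)]=\log\frac1{|x-y|}+g(x,y),\qquad g\text{ continuous on }\T^2 .
\end{equation}
For $\gamma\in(0,2)$, the formal metric tensor $e^{\gamma X}dx^2$ has a volume form $M$, which is a Gaussian multiplicative chaos, and a diffusion, the Liouville Brownian motion (LBM) of \cite{GRV,Ber}. The Liouville heat kernel $\p_t(x,y)$ is the transition density of the LBM with respect to $M$.

Maillard, Rhodes, Vargas and Zeitouni \cite{MRVZ} obtained the first off-diagonal bounds, for all fields \eqref{cov}. For fixed $x\ne y$ they read
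\begin{equation}\label{old}
\exp\big(-t^{-\frac1{1+\gamma^2/4}-o(1)}\big)\le \p_t(x,y)\le \exp\big(-t^{-\frac1{\beta_0-1}+o(1)}\big),
\end{equation}
with an explicit $\beta_0=\beta_0(\gamma)$. At $\gamma=\sqrt{8/3}$ the two exponents are $3/5$ and about $1/164$. For endpoints sampled from $M$ they obtained the same lower bound when $\gamma^2\le 8/3$ and a weaker one otherwise. They also conjectured a two-sided sub-Gaussian estimate governed by the dimension of the random geometry \cite[(1.3), (1.4)]{MRVZ}.

Later improvements concern the Gaussian free field (GFF). Andres and Kajino \cite{AK} lowered $\beta_0$ to $(2+\gamma)^2/2$. Ding, Zeitouni and Zhang \cite{DZZ2} proved that an exponent exists for fixed endpoints. It equals $1/(d_\gamma-1)$, where $d_\gamma>2$ is the exponent of Ding and Gwynne \cite{DG}, which is also the Hausdorff dimension \cite{GP} of the Liouville quantum gravity (LQG) metric \cite{DDDF,GM}. For $\gamma=\sqrt{8/3}$, where $d_\gamma=4$, Andres, Kajino, Kavvadias and Miller \cite{AKKM} proved uniform two-sided bounds with polylogarithmic errors.

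These results use the independence properties of the GFF, and their conclusion does depend on the field. Ding, Zeitouni and Zhang \cite{DZZ1}, building on \cite{DZ}, gave fields for which $g$ is bounded, and continuous off the diagonal, but whose exponent for $\gamma<1/2$ is arbitrarily close to $1/(1+\gamma^2/2)$. For small $\gamma$ this is not $1/(d_\gamma-1)$, since $d_\gamma\ge 2+c\gamma^{4/3}/\log(1/\gamma)$ by \cite{DGo,DG}. We show that this cannot happen in the class \eqref{cov}, and we close the gap in \eqref{old} for the whole class.

\subsubsection*{Description of the results}

Throughout the paper,
\[
d=d_\gamma,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \xi=\frac\gamma d,\qquad \alpha=\frac{(2-\gamma)^2}2,\qquad \beta=\frac{(2+\gamma)^2}2 .
\]
For $0<r<1$, let $X_r(z)$ be the average of $X$ over the square of side $r$ centered at $z$. Set
\begin{equation}\label{theta}
m(z,r)=r^{\gamma Q}e^{\gamma X_r(z)},\qquad
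\Theta(x,y)=\sup\big\{m(z,r):z\in\{x,y\},\ 0<r\le|x-y|\big\},
\end{equation}
and $\Theta(x,x)=0$. The quantity $\Theta^{1/d}$ takes the place of the quantum distance, which has not been constructed for general fields \eqref{cov}.

Our main result is the following. For every field \eqref{cov}, every $\gamma\in(0,2)$ and every $\eta>0$, there is almost surely a $t_0>0$ such that for all $t\le t_0$ and all $x,y\in\T$,
\begin{equation}\label{main}
t^{-1+\eta}\exp\Big(-t^{-\eta}\Big(\frac{\Theta(x,y)}t\Big)^{\frac1{d-1}}\Big)\le \p_t(x,y)\le
t^{-1-\eta}\exp\Big(-t^{\eta}\Big(\frac{\Theta(x,y)}t\Big)^{\frac1{d-1}}\Big).
\end{equation}
The two inequalities are Theorems \ref{th:upper} and \ref{th:lower}. Since $0<\Theta(x,y)<\infty$ off the diagonal, it follows that almost surely
\begin{equation}\label{exponent}
\lim_{t\to0}\frac{\log|\log\p_t(x,y)|}{\log(1/t)}=\frac1{d_\gamma-1}\qquad\text{simultaneously for all }x\ne y .
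\end{equation}
This covers endpoints sampled from $M$, for every $\gamma<2$. On the diagonal, \eqref{main} gives $\p_t(x,x)=t^{-1+o(1)}$ uniformly in $x$.

We also find the best Euclidean exponents. One may replace $\Theta(x,y)$ by $|x-y|^\alpha$ in the lower bound and by $|x-y|^\beta$ in the upper bound, and neither power can be improved (Corollary \ref{cor:euclid}).

\subsubsection*{Discussion}

If $g$ is locally in a Sobolev space $H^s$ with $s>2$, then $X$ is locally a GFF plus a H\"older function \cite{JSW}. When $g$ is only continuous, we have neither this coupling nor any independence between regions or scales. Kahane's inequality does not help, because it needs a convex or concave functional of the measure, and a small perturbation of the covariance need not have a sign.

We therefore replace distances by hierarchical quantities: at each of $n$ scales, one minimizes over a bounded number of coarse paths. Once each minimum is softened, the entries of the Hessian of the logarithm have absolute sum $O(n)$. Gaussian interpolation then changes the logarithm by $O(n)$ times the local oscillation of $g$, which is negligible. The only input from the theory of the LQG metric, besides its scaling, is a moment bound from \cite{DFGPS}.

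Gaussian interpolation goes back to Slepian and to Kahane \cite{Kah}, and its use with a soft maximum appears in \cite{Cha}. Comparing distances around and across annuli, and gluing loops together, are standard tools for the LQG metric \cite{DG,DFGPS}. The principle that $|\log\p_t|$ counts cells of comparable mass comes from \cite{DZZ2}, and the relation between such counts and the weights $e^{\xi X}$ from \cite{DG}.

By the example of \cite{DZZ1}, continuity of $g$ on the diagonal cannot be weakened to boundedness. We do not remove the factors $t^{\pm\eta}$, and for the GFF with $\gamma=\sqrt{8/3}$ the errors in \cite{AKKM} are smaller than ours. We do not know whether $t^{1/(d-1)}|\log\p_t(x,y)|$ stays bounded above and below for every continuous $g$. The case $\gamma=2$ is not treated.

\subsubsection*{Organization of the paper}

Section \ref{sec:setup} lists the results that we quote and proves a few estimates which use only the boundedness of $g$. Section \ref{sec:hier} compares $X$ with the GFF. Sections \ref{sec:upper} and \ref{sec:lower} contain the upper and the lower bound.

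\section{Setup}\label{sec:setup}

\subsection{Notation}

We take $\T=\R^2/\Z^2$ and write $|x-y|$ for its distance. We write $B(z,r)$ for open discs and $\A(z,r,R)=\{x:r<|x-z|<R\}$ for annuli. Discs of radius at most $1/4$ are identified with planar discs. The letters $c,C$ denote positive constants, which may be random in almost sure statements. They never depend on points, radii or times. References to \cite{MRVZ} use the numbering of its arXiv version.

\subsection{Log-correlated Gaussian fields}

With the convention $X_0(z)=X(z)$, integration of \eqref{cov} gives
\begin{equation}\label{covav}
\Cov(X_r(z),X_{r'}(z'))=-\log\max(r,r',|z-z'|)+O(1).
\end{equation}
Two pairs $(z,r)$ and $(z',r')$ are called \emph{$a$-comparable} if $\max(r,r',|z-z'|)\le a\min(r,r')$.

\begin{lemma}\label{lem:field}
The function $m$ has a continuous version. Almost surely, for all $\delta>0$ and $a\ge1$ there is $C$ such that for all $z$ and $r$,
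\begin{equation}\label{mrange}
C^{-1}r^{\beta+\delta}\le m(z,r)\le Cr^{\alpha-\delta},
\end{equation}
and $m(z',r')\le Cr^{-\delta}m(z,r)$ whenever $(z,r)$ and $(z',r')$ are $a$-comparable.
\end{lemma}

\begin{proof}
For comparable pairs, $X_r(z)-X_{r'}(z')=\langle X,\nu\rangle$, where $\nu$ has integral zero, is supported in $B(z,Cr)$, and satisfies $|\nu|\le Cr^{-2}$. In computing the variance we may replace $\log|x-y|$ by $\log(|x-y|/r)$. The variance is therefore at most $C\|\nu\|_1\le C(|z-z'|+|r-r'|)/r$, which gives continuity.

By the inequalities of Dudley and Borell, the oscillation of $X_r(z)$ over the pairs that are $10a$-comparable to a given pair has a Gaussian tail, uniformly in that pair. Take a union bound over the pairs $(z,2^{-j})$, $z\in2^{-j}\Z^2$. Almost surely these oscillations are $O(\sqrt j)$, which proves the last assertion. The same union bound and \eqref{covav} give $\sup_z|X_r(z)|\le(2+o(1))\log(1/r)$. This is \eqref{mrange}, because $\alpha=\gamma(Q-2)$ and $\beta=\gamma(Q+2)$.
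\end{proof}

\subsection{Liouville measure and Liouville Brownian motion}

Let $M(dx)=e^{\gamma X(x)-\frac{\gamma^2}2\E[X(x)^2]}dx$. By \cite[(2.4), (2.6)]{MRVZ}, for $p>0$,
\begin{equation}\label{Mfacts}
\E[M(B(z,r))^{-p}]\le C_p\,r^{-p\gamma Q-p^2\gamma^2/2},\qquad\text{and a.s.}\quad \sup_{z,r}r^{-\alpha/2}M(B(z,r))<\infty .
\end{equation}
The next two lemmas compare $M$ with $m$.

\begin{lemma}\label{lem:masslow}
Almost surely, for each $\delta>0$ there is $c>0$ such that $M(B(z,r))\ge cr^\delta m(z,r)$ for all $z$ and all $r\le1/4$.
\end{lemma}

\begin{proof}
Tilt the law of $X$ by $e^{p\gamma X_r(z)}$, whose mean is of order $r^{-p^2\gamma^2/2}$. By the Cameron--Martin theorem and \eqref{covav}, this multiplies $M$ on $B(z,r)$ by a density of order $r^{-p\gamma^2}$. Hence
\[
\E\Big[\Big(\frac{m(z,r)}{M(B(z,r))}\Big)^p\Big]\le Cr^{p\gamma Q+p^2\gamma^2/2}\,\E[M(B(z,r))^{-p}]\le C_p .
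\]
Take $p\delta\ge3$. The Borel--Cantelli lemma gives the claim for $r=2^{-j}$ and $z\in r\Z^2$. Every disc contains a comparable disc of this form, so Lemma \ref{lem:field} completes the proof.
\end{proof}

The ratio $M(B(z,r))/m(z,r)$ has a heavy upper tail. However, several separated sets are unlikely to be heavy together.

\begin{lemma}\label{lem:separated}
Let $k\ge1$ and $a>1$. Let $E_i\subset\A(z,s_i/a,as_i)$, $1\le i\le k$, be open sets with $\operatorname{dist}(E_i,E_l)\ge\max(s_i,s_l)/a$ for $i\ne l$. Then
\[
\E\prod_{i=1}^k\frac{M(E_i)}{m(z,s_i)}\le C(k,a).
\]
\end{lemma}

\begin{proof}
Regularize $M$ and apply Fatou's lemma. The expectation is at most
$\prod_is_i^{-\gamma Q}\int_{E_1\times\dots\times E_k}e^{\gamma^2\Sigma}\,dx_1\cdots dx_k$, where
\begin{align*}
\Sigma={}&\sum_{i<l}\Cov\big(X(x_i)-X_{s_i}(z),X(x_l)-X_{s_l}(z)\big)\\
&+\sum_i\Big(\tfrac12\Var X_{s_i}(z)-\Cov(X(x_i),X_{s_i}(z))\Big).
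\end{align*}
Each term of the first sum expands into four covariances equal to $-\log\max(s_i,s_l)+O(1)$, so it is $O(1)$. The $i$-th term of the second sum is $\frac12\log s_i+O(1)$. Since $|E_i|\le Cs_i^2$ and $\gamma Q=2+\gamma^2/2$, the powers of $s_i$ cancel.
\end{proof}

The LBM $\LB$ is Brownian motion time-changed by the additive functional with Revuz measure $M$. Almost surely it is a strong Markov process with continuous paths, defined from every starting point; see \cite{GRV} and \cite[Section 2.3]{MRVZ}. We write $P_x,E_x$ for its law given $X$, and $T_D$ for its exit time from $D$. Its hitting probabilities are those of Brownian motion.

Let $D$ be a disc or an annulus of radius at most $1/4$, with Brownian Green function $G_D(x,y)\le\frac1\pi\log\frac1{|x-y|}$. Let $J$ be the time that $\LB$ spends in a Borel set $F\subset D$ before $T_D$. The Revuz correspondence and the Markov property give
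\begin{equation}\label{kac}
E_xJ=\int_FG_D(x,y)M(dy),\qquad E_xJ^2\le2\,E_xJ\,\sup_yE_yJ .
\end{equation}
Splitting the integral at $|x-y|=\min(s,\frac12)^{4/\alpha}$ and using \eqref{Mfacts}, we get
\begin{equation}\label{occ}
M(F)\le s\quad\Longrightarrow\quad\sup_xE_xJ\le Cs\log(2+1/s).
\end{equation}

We quote two results on the heat kernel. First, by \cite[Theorem 3.3]{MRVZ} and its proof, $\p$ is jointly continuous and
\begin{gather}
\p_t(x,y)=\frac1{M(\T)}+\sum_{i\ge1}e^{-\lambda_it}e_i(x)e_i(y),\label{spectral}\\
e_i(x)-e_i(y)=\lambda_i\int\big(G(x,z)-G(y,z)\big)e_i(z)M(dz).\notag
\end{gather}
Here $\lambda_i>0$, and $G$ is the Green function of the torus, a multiple of $\log|x-y|$ plus a Lipschitz function. In particular $\p_t(x,x)$ decreases in $t$.

Second, by \cite[Theorem 4.2]{MRVZ}, for each small $\delta>0$ there is a deterministic $\beta'>1$ such that $\p_t(x,y)\le Ct^{-1-\delta}\exp(-c(|x-y|^{\beta'}/t)^{1/(\beta'-1)})$ for $t\le1$. We need only two consequences: for some $c_1=c_1(\gamma)$ and every $\delta>0$,
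\begin{equation}\label{crude}
\p_t(x,y)\le C_\delta\,t^{-1-\delta},\qquad \p_t(x,y)\le C|x-y|^{-c_1}\qquad(t\le1).
\end{equation}

\begin{lemma}\label{lem:holder}
Almost surely, $|\p_t(x,y)-\p_t(y,y)|\le Ct^{-3}|x-y|^{\alpha/4}$ for all $x,y$ and $t\le1$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and \eqref{crude},
\[
\sum_i\lambda_ie^{-\lambda_it}|e_i(z)e_i(y)|\le\frac2t\sup_w\p_{t/2}(w,w)\le Ct^{-3}.
\]
By \eqref{spectral}, the difference is thus at most $Ct^{-3}\int|G(x,z)-G(y,z)|M(dz)$. The integrand is at most $C|x-y|^{\alpha/4}(|x-z|^{-\alpha/4}+|y-z|^{-\alpha/4})$, and we conclude by \eqref{Mfacts}.
\end{proof}

\subsection{The metric of the free field}

Let $h$ be the whole-plane GFF with zero average on the unit circle. On test functions of integral zero its covariance kernel is $-\log|x-y|$, and its law modulo constants is invariant under translations and dilations. We write $h_r(z)$ for its square averages.

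Let $D_h$ be the $\gamma$-LQG metric \cite{DDDF,GM}. It is a length metric inducing the Euclidean topology. It satisfies $D_{h+c}=e^{\xi c}D_h$ for constants $c$ and, for fixed $z$ and $r$, $D_h(rx+z,ry+z)=D_{h(r\cdot+z)+Q\log r}(x,y)$.

We use \cite[Theorem 1.9]{DFGPS}: if $K_1,K_2$ are disjoint continua, not reduced to points, in a connected open set $O$, then the infimum of the $D_h$-lengths of paths in $O$ from $K_1$ to $K_2$ has finite moments of all real orders.

By a \emph{loop around} $(z,r)$ we mean a closed curve in $\A(z,1.1r,1.4r)$ with nonzero winding number about $z$. Let $\ar(z,r)$ be the infimum of the $D_h$-lengths of such loops, and let
\[
\ac(z,r)=\inf\{D_h(x,y):x,y\in B(z,3r),\ |x-y|\ge r/3\}.
\]

\begin{lemma}\label{lem:lqg}
For each $p>0$, the $p$-th moments of $\ar(z,r)/(r^{\xi Q}e^{\xi h_r(z)})$ and of $r^{\xi Q}e^{\xi h_r(z)}/\ac(z,r)$ are finite and do not depend on $(z,r)$.
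\end{lemma}

\begin{proof}
By scaling we may take $(z,r)=(0,1)$, where $e^{\xi h_1(0)}$ is lognormal. Cover $B(0,3)$ by finitely many closed discs of radius $1/20$. Then $\ac(0,1)$ is at least the smallest $D_h$-distance between two disjoint discs of the cover.

Next, inscribe a regular $12$-gon in $\partial B(0,5/4)$, prolong its sides slightly, and thicken them into thin open rectangles. Join two small discs at the ends of each rectangle by a path inside it. Consecutive paths cross, so their union contains a loop around $(0,1)$. The quoted theorem now gives both bounds.
\end{proof}

\section{Hierarchical distances and their universality}\label{sec:hier}

In this section all constants are deterministic and independent of the parameter $L$.

\subsection{Definitions and statement}

Let $L\ge101$ be an odd integer and $r_j=L^{-j}$. A \emph{node} of level $j\ge1$ is a pair $v=(z_v,r_v)$ with $r_v=r_j$ and $z_v\in r_j\Z^2$. Its \emph{cell} $S_v$ is the closed square of side $r_v$ centered at $z_v$. Since $L$ is odd, each cell is tiled by cells of the next level. We write $\lambda B_v=B(z_v,\lambda r_v)$, and note that $S_v\subset0.71B_v$.

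The \emph{children} of $v$ are the nodes $u$ of the next level with $z_u\in2B_v$. There are at most $b=25L^2$ of them. A node may be a child of several nodes. A set $P$ of children of $v$ is called
\begin{itemize}
\item a \emph{ring} if it consists of the children whose cells meet some given loop around $v$;
\item a \emph{chain} if $\bigcup_{u\in P}\overline{2B_u}$ contains a path of diameter at least $r_v/2$.
\end{itemize}
Put $w(v)=m(v)^{1/d}=r_v^{\xi Q}e^{\xi X_{r_v}(z_v)}$. Given $n$, set $U_n(v)=V_n(v)=w(v)$ at level $n$. At levels $j<n$, define recursively
\begin{equation}\label{rec}
U_n(v)=\min_{P\text{ ring}}\sum_{u\in P}U_n(u),\qquad V_n(v)=\min_{P\text{ chain}}\sum_{u\in P}V_n(u).
\end{equation}
Every ring is a chain, so $V_n\le U_n$.

\begin{theorem}\label{th:hier}
For every $p\ge1$ there are $L$ and $j_0$ such that, for $n\ge j\ge j_0$ and every node $v$ of level $j$,
\[
\E\big[(U_n(v)/w(v))^p\big]\le L^{4(n-j)},\qquad \E\big[(w(v)/V_n(v))^p\big]\le L^{4(n-j)} .
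\]
\end{theorem}

The proof rests on two lemmas. The same definitions make sense in the plane with $h$ in place of $X$, and we mark the resulting quantities with a superscript $h$.

\begin{lemma}\label{lem:gff}
For every $p\ge1$ there is $C_p$ such that, for every node $v$ of level $j\le n$, the $p$-th moments of $U^h_n(v)/w^h(v)$ and $w^h(v)/V^h_n(v)$ are at most $(C_pL^3)^{n-j}$.
\end{lemma}

\begin{lemma}\label{lem:smooth}
Let $v$ have level $j\le n$. Let $\Phi$ be either $\log U_n(v)$ or $\log V_n(v)$, viewed as a function of the variables $y_u=\log w(u)$, where $u$ runs over the descendants of $v$ at level $n$. There is a smooth function $\widetilde\Phi$ whose gradient is everywhere a probability vector, and such that
\[
|\widetilde\Phi-\Phi|\le n-j,\qquad\sum_{u,u'}|\partial_u\partial_{u'}\widetilde\Phi|\le4b(n-j).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:hier}, given the lemmas]
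We may assume $j<n$. The cells of all descendants of $v$ lie in $3B_v$, which we identify with a planar disc. Consider the Gaussian vectors
\[
Y^1_u=\log\frac{w(u)}{w(v)},\qquad Y^0_u=\log\frac{w^h(u)}{w^h(v)},
\]
indexed by the descendants of level $n$, and take them independent. They have the same mean $\bar Y$. Their coordinates test the fields against functions of integral zero. Hence their covariances satisfy
\[
|\Sigma^1_{uu'}-\Sigma^0_{uu'}|\le2\xi^2\omega_j,
\]
where $\omega_j$ is the largest oscillation of $g$ on a set $B(z,3r_j)^2$. Since $g$ is continuous, $\omega_j\to0$.

Let $Y^s=\bar Y+\sqrt s\,(Y^1-\bar Y)+\sqrt{1-s}\,(Y^0-\bar Y)$ and $\varphi(s)=\E e^{\lambda\widetilde\Phi(Y^s)}$, with $\lambda=p$ in the case of $U_n$ and $\lambda=-p$ in the case of $V_n$. Gaussian integration by parts gives, for $0<s<1$,
\[
\varphi'(s)=\frac12\sum_{u,u'}(\Sigma^1_{uu'}-\Sigma^0_{uu'})\,
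\E\Big[\big(\lambda\,\partial_u\partial_{u'}\widetilde\Phi+\lambda^2\,\partial_u\widetilde\Phi\,\partial_{u'}\widetilde\Phi\big)(Y^s)\,e^{\lambda\widetilde\Phi(Y^s)}\Big].
\]
By Lemma \ref{lem:smooth}, $|\varphi'|\le\xi^2\omega_j(4bp+p^2)(n-j)\,\varphi$.

First choose $L\ge e^{2p+1}C_p$, with $C_p$ from Lemma \ref{lem:gff}. Then choose $j_0$ so that $\xi^2\omega_j(4bp+p^2)\le1$ for $j\ge j_0$. We get $\varphi(1)\le e^{n-j}\varphi(0)$, and hence
\[
\E e^{\lambda\Phi(Y^1)}\le e^{(2p+1)(n-j)}\,\E e^{\lambda\Phi(Y^0)} .
\]
The recursions \eqref{rec} are homogeneous of degree one. So $e^{\Phi(Y^1)}$ is $U_n(v)/w(v)$ or $V_n(v)/w(v)$, and likewise for $Y^0$. Lemma \ref{lem:gff} completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:smooth}}

Let $\mathcal F$ be the family of rings, or of chains, of a node. For a vector $y$ indexed by its children, set
\[
f_P(y)=\log\sum_{u\in P}e^{y_u},\qquad\Psi(y)=-\frac1b\log\sum_{P\in\mathcal F}e^{-bf_P(y)} .
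\]
Since $|\mathcal F|\le2^b$, we have $|\Psi-\min_Pf_P|\le1$. The gradient $\pi_P$ of $f_P$ is a probability vector, and $\nabla^2f_P=\operatorname{diag}(\pi_P)-\pi_P\otimes\pi_P$. With the probability weights $q_P\propto e^{-bf_P}$,
\[
\nabla\Psi=\sum_Pq_P\pi_P,\qquad
\nabla^2\Psi=\sum_Pq_P\nabla^2f_P-b\Big(\sum_Pq_P\,\pi_P\otimes\pi_P-\nabla\Psi\otimes\nabla\Psi\Big).
\]
Write $\|\cdot\|_1$ for the sum of the absolute values of the entries of a matrix. Then $\nabla\Psi$ is a probability vector and $\|\nabla^2\Psi\|_1\le2+2b\le4b$.

Define $\widetilde\Phi_u=y_u$ at level $n$, and $\widetilde\Phi_v=\Psi((\widetilde\Phi_u)_{u\text{ child of }v})$ at smaller levels. By induction every $\nabla\widetilde\Phi_v$ is a probability vector. The function $\Psi$ is $1$-Lipschitz for the supremum norm, so each level adds at most $1$ to the error $|\widetilde\Phi-\Phi|$. Finally,
\[
\nabla^2\widetilde\Phi_v=\sum_u\partial_u\Psi\;\nabla^2\widetilde\Phi_u+\sum_{u,u'}\partial_u\partial_{u'}\Psi\;\nabla\widetilde\Phi_u\otimes\nabla\widetilde\Phi_{u'} .
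\]
Hence $\|\nabla^2\widetilde\Phi_v\|_1\le\max_u\|\nabla^2\widetilde\Phi_u\|_1+4b$. \qed

\subsection{Proof of Lemma \ref{lem:gff}}

We begin with a topological fact, which is used again in Section \ref{sec:lower}. A continuum $K$ \emph{surrounds} $v$ if $K\subset\overline{1.5B_v}\setminus B_v$ and if $K$ meets every connected set that intersects both $B_v$ and the complement of $\overline{1.5B_v}$. A loop around $v$ surrounds $v$. Every point of a continuum surrounding $v$ is within $2.3r_v$ of every point of $S_v$.

\begin{lemma}\label{lem:top}
Let $P$ be the set of nodes of a given level whose cells meet a given path, and let $K_u$ surround $u$ for each $u\in P$. Then the intersection graph of $(K_u)_{u\in P}$ is connected. If $P$ is a ring of $v$, then $\bigcup_{u\in P}K_u$ surrounds $v$.
\end{lemma}

\begin{proof}
Cells are closed, so $P$ is connected for nearest-neighbor adjacency. Let $u,u'$ be adjacent. The set $K_{u'}$ meets the ray from $z_{u'}$ through $z_u$ at a point of $B_u$. It meets the opposite ray at distance at least $2r_u$ from $z_u$. Hence it meets $K_u$.

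Now let $P$ be the ring of a loop $\Gamma$. The union is a continuum within distance $2.3r_v/L$ of $\Gamma$, so it lies in $\overline{1.5B_v}\setminus B_v$. A connected set that intersects both $B_v$ and the complement of $\overline{1.5B_v}$ meets $\Gamma$. It therefore meets $B_u$ for some $u\in P$. It is not contained in $\overline{1.5B_u}$, so it meets $K_u$.
\end{proof}

For the rest of this section we drop the superscript $h$.

\subsubsection*{Step 1: One level}

Define
\[
Z_v^+=\frac1{w(v)}\min_{P\text{ ring}}\sum_{u\in P}w(u),\qquad
Z_v^-=w(v)\Big/\min_{P\text{ chain}}\sum_{u\in P}w(u).
\]
We claim that for every $p\ge1$,
\begin{equation}\label{onestep}
\E[(Z_v^\pm)^p]\le C_pL .
\end{equation}
Take a loop around $v$ of length at most $2\,\ar(v)$, and let $P$ be its ring. For $u\in P$ the loop travels from $S_u$ to $\partial(2B_u)$, so it has length at least $\ac(u)$ inside $\overline{2B_u}$. A point belongs to at most $25$ of these discs. Thus $\sum_{u\in P}\ac(u)\le50\,\ar(v)$, and
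\[
Z_v^+\le50\,\frac{\ar(v)}{w(v)}\,\max_{u\text{ child of }v}\frac{w(u)}{\ac(u)} .
\]

Next let $P$ be a chain, and let $P'$ be the set of nodes of the same level whose cells meet the path in the definition of a chain. For each $u'\in P'$ there is $u\in P$ with $|z_u-z_{u'}|\le3r_u$, and each $u$ serves at most $49$ nodes $u'$. Choose a loop around each $u'\in P'$ of length at most $2\,\ar(u')$. By Lemma \ref{lem:top} the union of these loops is connected. It lies in $3B_v$ and has diameter at least $r_v/2-5r_v/L\ge r_v/3$. Hence $\ac(v)\le2\sum_{u'\in P'}\ar(u')$, and
\[
Z_v^-\le98\,\frac{w(v)}{\ac(v)}\,\max_{u\text{ child of }v,\ |z_{u'}-z_u|\le3r_u}\frac{\ar(u')}{w(u)} .
\]
Both maxima have at most $CL^2$ terms. Each term has bounded moments of all orders, by Lemma \ref{lem:lqg} and because $\log(w(u')/w(u))$ is a centered Gaussian variable of bounded variance. Cauchy--Schwarz now gives \eqref{onestep}.

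\subsubsection*{Step 2: Decoupling the levels}

By \eqref{rec}, $U_n(v)/w(v)\le Z^+_v\max_uU_n(u)/w(u)$ and $w(v)/V_n(v)\le Z_v^-\max_uw(u)/V_n(u)$, where $u$ runs over the children of $v$. Iterating, we get
\begin{equation}\label{lines}
\frac{U_n(v)}{w(v)}\le\max\prod_{i=j}^{n-1}Z^+_{v_i},\qquad\frac{w(v)}{V_n(v)}\le\max\prod_{i=j}^{n-1}Z^-_{v_i}.
\end{equation}
The maxima are over the at most $b^{n-j}$ lines of descent $v=v_j,\dots,v_{n-1}$. Fix such a line.

We use the following form of the Brascamp--Lieb inequality \cite[Theorem 1(i)]{CDP}. Let $W_i$ be finitely many centered, jointly Gaussian vectors such that $\Var\sum_i\langle a_i,W_i\rangle\le q\sum_i\Var\langle a_i,W_i\rangle$ for all vectors $a_i$. Then for nonnegative measurable $f_i$,
\begin{equation}\label{BL}
\E\prod_if_i(W_i)\le\prod_i\big(\E f_i(W_i)^q\big)^{1/q}.
\end{equation}

The variables $Z^\pm_{v_i}$ are functions of $W_i=(h_{r_u}(z_u)-h_{r_i}(z_{v_i}))_{u\text{ child of }v_i}$. A linear combination of the coordinates of $W_i$ has the form $\langle h,\nu\rangle$, where $\nu=\sum_ua_u\mathbf 1_{S_u}$ has integral zero and $u$ runs over the children of $v_i$. Let $\phi_\nu(x)=-\int\log|x-y|\,\nu(y)\,dy$. Then $-\Delta\phi_\nu=2\pi\nu$ and
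\[
\|\nu\|^2:=\Var\langle h,\nu\rangle=\frac1{2\pi}\int|\nabla\phi_\nu|^2 .
\]
Let $\psi_u$ be a rescaled copy of a fixed smooth bump, supported inside $S_u$, with $\int\psi_u=r_{i+1}^2$. Put $\psi=\sum_ua_u\psi_u$. Then $\int|\nabla\psi|^2=C\sum_ua_u^2$, and
\[
r_{i+1}^2\sum_ua_u^2=\int\nu\psi=\frac1{2\pi}\int\nabla\phi_\nu\cdot\nabla\psi\le C\|\nu\|\Big(\sum_ua_u^2\Big)^{1/2}.
\]
There are at most $25L^2$ children, so $\|\nu\|_{L^1}=r_{i+1}^2\sum_u|a_u|\le CL\|\nu\|$. Moreover $|\nabla\phi_\nu|\le C\|\nu\|_{L^1}/r_{i+1}$, as one checks cell by cell.

Let $\nu'$ be a function of the same kind for $v_l$, with $l>i$. It has integral zero and is supported in $3B_{v_l}$. Therefore
\[
|\Cov(\langle h,\nu\rangle,\langle h,\nu'\rangle)|=\Big|\int\phi_\nu\,\nu'\Big|
\le3r_l\,\|\nabla\phi_\nu\|_\infty\|\nu'\|_{L^1}\le CL^{3-(l-i)}\|\nu\|\,\|\nu'\| .
\]
Use this when $l-i\ge4$, and Cauchy--Schwarz otherwise. The hypothesis of \eqref{BL} then holds with an absolute constant $q\ge1$. By \eqref{onestep},
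\[
\E\prod_{i=j}^{n-1}(Z^\pm_{v_i})^p\le(C_{pq}L)^{(n-j)/q}.
\]
Summing over the lines of descent in \eqref{lines} proves Lemma \ref{lem:gff}. \qed

\section{Upper bounds on the heat kernel}\label{sec:upper}

\begin{theorem}\label{th:upper}
For each $\eta>0$ there is almost surely a $t_0>0$ such that for all $t\le t_0$ and $x,y\in\T$,
\[
\p_t(x,y)\le t^{-1-\eta}\exp\big(-t^\eta(\Theta(x,y)/t)^{1/(d-1)}\big).
\]
\end{theorem}

Here and in Section \ref{sec:lower}, it suffices to take $\eta<1/100$ and to prove the bound with $C(\gamma)\eta$ in place of $\eta$.

\subsection{Preliminaries on the random field}\label{sec:prelim}

Set
\[
\chi=8/\alpha,\qquad\delta=\eta/(3\chi),\qquad k=\lceil3/\delta\rceil,\qquad\epsilon=1/(10k).
\]
Let $L$ and $j_0$ be given by Theorem \ref{th:hier} with $p=7/\delta$. For small $t$, let $n$ be the least integer with $r_n\le t^\chi$, and let $\ell=\log(1/t)$. Then $n\le C\ell$, and for any constant $C$ we have $Cr_n^{-2\delta}\le t^{-\eta}$ once $t$ is small.

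From now on all nodes have levels in $[j_0,n]$, and ``comparable'' means $10L^{j_0}$-comparable. In particular a node is comparable to its children. Almost surely, the following hold for all small $t$.
\begin{enumerate}
\item[(A1)] We have $m\le t^{-\eta}$ everywhere. If $r\le10t^\chi$, then $m(z,r)\le t^3$ and $M(B(z,2r))\le t^3$.
\item[(A2)] $m(z',r')\le t^{-\eta}m(z,r)$ for comparable pairs with $r,r'\ge r_n$.
\item[(A3)] $M(B(y,\epsilon r_v/2))\ge t^\eta m(v)$ for every node $v$ and every $y\in2B_v$.
\item[(A4)] For every node $v$ there is a circle $\Gamma_v$ centered at $z_v$, with radius in $[1.1r_v,1.4r_v]$, whose open $\epsilon r_v$-neighborhood $\A_v$ satisfies $M(\A_v)\le t^{-\eta}m(v)$.
\item[(A5)] For every $z\in r_n\Z^2$, at most $2k$ levels $i\in[j_0,n]$ are \emph{bad for $z$}, meaning that $M(\A(z,r_{i+1},5r_i))>t^{-\eta}m(z,r_i)$.
\item[(A6)] $t^\eta m(v)^{1/d}\le V_n(v)\le U_n(v)\le t^{-\eta}m(v)^{1/d}$ for every node $v$.
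\end{enumerate}

Properties (A1)--(A3) follow from Lemmas \ref{lem:field} and \ref{lem:masslow} and from \eqref{Mfacts}. We prove the other three with $r_n^{\delta}$ in place of $t^\eta$, so that they depend on $t$ only through $n$. There are at most $2L^{2n}$ nodes. By the Borel--Cantelli lemma, it suffices to bound the probability of failure at a given node or point by $Cn^kL^{-3n}$.

For (A6), use Theorem \ref{th:hier} and Markov's inequality. For (A4), apply Lemma \ref{lem:separated} to the $\epsilon r_v$-neighborhoods of the $k$ circles of radii $(1.1+3i\epsilon)r_v$, $1\le i\le k$. The probability that all of them have mass above $r_n^{-\delta}m(v)$ is at most $Cr_n^{k\delta}\le CL^{-3n}$. If (A5) fails, there are $k$ bad levels of the same parity. The corresponding annuli satisfy the hypothesis of Lemma \ref{lem:separated} with $a=2L$, and there are at most $n^k$ choices of levels.

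The rest of the argument is deterministic. All inequalities below are claimed for $t$ smaller than a random threshold, which does not depend on the points, the nodes, or the parameter $\tau$ that we now introduce.

Given $\tau\in[t^3,1]$, call a node \emph{heavy} if $m(v)>\tau$ and \emph{light} otherwise. Call it \emph{active} if it is heavy or is a child of a heavy node. By (A1), all nodes of level $n$ are light. By (A2) and (A6),
\begin{equation}\label{active}
u\text{ light and active}\ \Longrightarrow\ m(u)\ge t^\eta\tau,\quad t^{2\eta}\tau^{1/d}\le V_n(u)\le U_n(u)\le t^{-\eta}\tau^{1/d}.
\end{equation}

\subsection{Laplace transform of exit times}

Set $\Lambda(v)=-\log\sup_{x\in B_v}E_x[\exp(-T_{2B_v}/\tau)]\ge0$.

\begin{proposition}\label{prop:laplace}
If $v$ is heavy, then $\Lambda(v)\ge t^{5\eta}(m(v)/\tau)^{1/d}$.
\end{proposition}

\begin{proof}
By (A6), it suffices to show that every active node satisfies
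\begin{equation}\label{indup}
\Lambda(v)\ge t^{4\eta}\tau^{-1/d}V_n(v).
\end{equation}
We use downward induction on the level.

Suppose that $v$ is light and active. Then $\mu:=M(B_v)\ge t^{2\eta}\tau$ by (A3) and \eqref{active}. Let $J$ be the time spent in $B_v$ before $T_{2B_v}$, and let $x\in B_v$. Since $G_{2B_v}\ge c$ on $B_v\times B_v$, we have $E_xJ\ge c\mu$. By \eqref{occ}, $\sup_yE_yJ\le C\mu\ell$. The Paley--Zygmund inequality and \eqref{kac} give $P_x(J\ge c\mu/2)\ge c'/\ell$. Hence
\[
1-E_x[\exp(-T_{2B_v}/\tau)]\ge c''t^{2\eta}/\ell\ge t^{3\eta}.
\]
So $\Lambda(v)\ge t^{3\eta}$, and \eqref{indup} follows from \eqref{active}.

Suppose that $v$ is heavy, so that its children are active. By \eqref{rec} and the induction hypothesis, it is enough to prove
\begin{equation}\label{super}
\Lambda(v)\ge\min_{P\text{ chain}}\sum_{u\in P}\Lambda(u).
\end{equation}
Start $\LB$ at $x\in B_v$ and put $\sigma_0=0$. If $\LB_{\sigma_i}\in1.7B_v$, choose by a fixed rule a child $u_{i+1}$ whose cell contains $\LB_{\sigma_i}$, and let $\sigma_{i+1}$ be the next exit time from $2B_{u_{i+1}}$. Stop at the first $N$ with $\LB_{\sigma_N}\notin1.7B_v$.

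All these discs lie in $2B_v$, and each step has displacement at least $r_v/L$. So $N$ is finite and $\sigma_N\le T_{2B_v}$. The path $\LB[0,\sigma_N]$ has diameter at least $0.7r_v$, so $\{u_1,\dots,u_N\}$ is a chain. By the strong Markov property, the process $\exp(-\sigma_i/\tau+\sum_{l\le i}\Lambda(u_l))$, stopped at $N$, is a supermartingale. By Fatou's lemma its expectation at time $N$ is at most $1$, which gives \eqref{super}.
\end{proof}

\subsection{Proof of Theorem \ref{th:upper}}

Write $\Theta=\Theta(x,y)$ and $I=(\Theta/t)^{1/(d-1)}$. If $t^{14\eta}I<1$, the result follows from \eqref{crude}. Assume therefore that $t^{14\eta}I\ge1$, so that $\Theta\ge t$.

By Lemma \ref{lem:field} the supremum in \eqref{theta} is attained. By symmetry we may assume that $\Theta=m(x,r)$ with $r\le|x-y|$. By (A1), $r>10t^\chi$. Let $j\ge j_0$ be minimal with $r_j\le r/10$. Then $j\le n$. Let $v$ be a node of level $j$ with $x\in S_v$. It is comparable to $(x,r)$, so $m(v)\ge t^\eta\Theta$.

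Take $\tau=t^{1-14\eta}/I$. Since $d>2$, (A1) gives $I\le t^{-2}$, so $\tau\in[t^3,t]$. Moreover $\Theta/\tau=t^{14\eta}I^d$, whence
\[
(m(v)/\tau)^{1/d}\ge t^{8\eta}I>1 .
\]
Thus $v$ is heavy, and Proposition \ref{prop:laplace} gives
\[
P_x(T_{2B_v}\le t)\le e^{t/\tau-\Lambda(v)}\le\exp(t^{14\eta}I-t^{13\eta}I)\le\exp(-t^{14\eta}I).
\]
The point $y$ is at distance at least $r/2\ge t^\chi$ from $2B_v$. Apply the strong Markov property at $T_{2B_v}$ to the event $\{\LB_t\in B(y,s)\}$, divide by $M(B(y,s))$, and let $s\to0$. With the second bound in \eqref{crude}, we get
\[
\p_t(x,y)\le Ct^{-c_1\chi}\exp(-t^{14\eta}I).
\]
We also have $\p_t(x,y)\le t^{-1-\eta}$. The geometric mean of these two bounds, with weights $\eta$ and $1-\eta$, is at most $t^{-1-(1+c_1\chi)\eta}\exp(-t^{15\eta}I)$. \qed

\section{Lower bounds on the heat kernel}\label{sec:lower}

\begin{theorem}\label{th:lower}
For each $\eta>0$ there is almost surely a $t_0>0$ such that for all $t\le t_0$ and $x,y\in\T$,
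\[
\p_t(x,y)\ge t^{-1+\eta}\exp\big(-t^{-\eta}(\Theta(x,y)/t)^{1/(d-1)}\big).
\]
\end{theorem}

We keep the setting of Section \ref{sec:prelim}. The LBM will travel along the circles $\Gamma_v$ of light nodes. Each circle costs a time close to $\tau$ and a polylogarithmic factor in probability, and $U_n$ controls the number of circles.

\subsection{Linking points through annuli of small mass}

Let $\rho=t^{2\chi}$, and let $H_y$ be the first time at which $\LB$ is in $\overline{B(y,\rho)}$. Say that $x$ and $y$ are \emph{linked} if
\[
P_{x'}(H_y\le t^{-3\eta}\tau)\ge\ell^{-3}\quad\text{for all }x'\in\overline{B(x,\rho)},
\]
and if the same holds with $x$ and $y$ exchanged. Let $\Nt$ be the resulting graph distance on $\T$, and let $\diam_\tau$ denote diameter for $\Nt$. By the strong Markov property,
\begin{equation}\label{travel}
\Nt(x,y)\le N\quad\Longrightarrow\quad P_x(H_y\le Nt^{-3\eta}\tau)\ge\ell^{-3N}.
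\end{equation}
The \emph{core} of $\A(z,r,R)$ is the set $\{x:(1+\epsilon/2)r\le|x-z|\le(1-\epsilon/2)R\}$. The core of $B(z,R)$ is defined in the same way with $r=0$.

\begin{lemma}\label{lem:link}
Let $D$ be a disc or an annulus with radii in $[r_{n+1},1/4]$. If $M(D)\le t^{-\eta}\tau$, then any two points $x,y$ of its core are linked.
\end{lemma}

\begin{proof}
Let $x'\in\overline{B(x,\rho)}$. Since $\rho/r_{n+1}\to0$, Lemma \ref{lem:bm} with $\theta=\epsilon/4$ gives $P_{x'}(H_y<T_D)\ge c\ell^{-2}$. By \eqref{occ} and Markov's inequality, $P_{x'}(T_D>t^{-3\eta}\tau)\le C\ell t^{2\eta}$. The difference exceeds $\ell^{-3}$.
\end{proof}

\begin{proposition}\label{prop:loops}
Every node $v$ is surrounded by a continuum $K_v$ with the following properties. If $v$ is light, then $K_v=\Gamma_v$ and $\diam_\tau K_v\le1$. If $v$ is heavy, then $\diam_\tau K_v\le t^{-3\eta}(m(v)/\tau)^{1/d}$.
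\end{proposition}

\begin{proof}
The circle $\Gamma_v$ lies in the core of $\A_v$, so the light case follows from (A4) and Lemma \ref{lem:link}. For active nodes we prove, by downward induction on the level, that
\[
\diam_\tau K_v\le t^{-2\eta}\tau^{-1/d}U_n(v).
\]
If $v$ is light, this follows from \eqref{active}. If $v$ is heavy, take a ring $P$ attaining the minimum in \eqref{rec}, and put $K_v=\bigcup_{u\in P}K_u$. By Lemma \ref{lem:top}, $K_v$ surrounds $v$ and $\diam_\tau K_v\le\sum_{u\in P}\diam_\tau K_u$. This closes the induction, and (A6) gives the stated bound.
\end{proof}

\subsection{Chaining across scales}

For $x\in\T$, choose nodes $v_i(x)$ of level $i$, $j_0\le i\le n$, whose cells are nested and contain $x$. Write $K_i(x)=K_{v_i(x)}$ and $\Theta_i(x)=\sup_{r\le r_i}m(x,r)$. In this subsection the constants depend only on $\gamma,\eta,L$ and $j_0$.

\begin{lemma}\label{lem:radial}
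For $j_0\le j\le n$,
\[
\diam_\tau(\{x\}\cup K_j(x))\le t^{-5\eta}\big(1+(\Theta_j(x)/\tau)^{1/d}\big).
\]
If $\Theta_j(x)\le t^{2\eta}\tau$, this diameter is at most a constant $C$.
\end{lemma}

\begin{proof}
Put $\Delta=1$ if $\Theta_j(x)\le t^{2\eta}\tau$, and $\Delta=1+t^{-4\eta}(\Theta_j(x)/\tau)^{1/d}$ otherwise. Let $u$ be a node comparable to $(x,r_i)$ for some $i\in[j,n]$. By (A2), $m(u)\le t^{-\eta}\Theta_j(x)$, so $\diam_\tau K_u\le\Delta$ by Proposition \ref{prop:loops}.

The set $\{x\}\cup K_n(x)$ lies in the core of $2B_{v_n(x)}$. By (A1) and Lemma \ref{lem:link}, its diameter is at most $1$.

Let $j\le i<n$. Take a segment of length $3r_i$ starting at $x$, and consider the at most $C$ nodes $u$ of level $i+1$ whose cells meet it. They are comparable to $(x,r_i)$. By Lemma \ref{lem:top}, the union of their continua $K_u$ is connected. This union contains $K_{i+1}(x)\subset B_{v_i(x)}$. It also comes within $2.3r_{i+1}$ of the far end of the segment, so it leaves $\overline{1.5B_{v_i(x)}}$. It therefore meets $K_i(x)$, and
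\begin{equation}\label{next}
\diam_\tau(K_i(x)\cup K_{i+1}(x))\le C\Delta .
\end{equation}
Summing over the at most $C\ell$ values of $i$ gives the first bound.

Now let $\Theta_j(x)\le t^{2\eta}\tau$, and let $z$ be the center of $v_n(x)$. Suppose that no level in $[i,i']\subset[j,n]$ is bad for $z$. By (A2),
\[
M(\A(z,r_{i'+1},5r_i))\le n\,t^{-2\eta}\Theta_j(x)\le t^{-\eta}\tau .
\]
The points of $K_l(x)$ are at distance between $0.29r_l$ and $2.3r_l$ from $z$. So $K_i(x)\cup K_{i'}(x)$ lies in the core of this annulus, and has diameter at most $1$ by Lemma \ref{lem:link}. By (A5), the interval $[j,n]$ splits into at most $2k$ bad levels and $2k+1$ such intervals. We need \eqref{next} only to pass from one piece to the next, which gives the second bound.
\end{proof}

\begin{proposition}\label{prop:chain}
For all $x,y\in\T$, we have $\Nt(x,y)\le t^{-6\eta}(1+(\Theta(x,y)/\tau)^{1/d})$. If $\Theta(x,y)\le t^{2\eta}\tau$, then $\Nt(x,y)\le C$.
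\end{proposition}

\begin{proof}
If $|x-y|\le r_n$, the two points are linked, by (A1) and Lemma \ref{lem:link} applied to $B(x,2r_n)$. Otherwise let $j\ge j_0$ be minimal with $r_j\le|x-y|$. Then $j\le n$, $|x-y|\le L^{j_0}r_j$, and $\Theta_j(x),\Theta_j(y)\le\Theta(x,y)$.

At most $C$ cells of level $j$ meet a shortest segment from $x$ to $y$. Their nodes include $v_j(x)$ and $v_j(y)$. They are comparable to $(x,r_j)$, so they satisfy $m(u)\le t^{-\eta}\Theta(x,y)$. Connect $K_j(x)$ to $K_j(y)$ through their continua, using Lemma \ref{lem:top} and Proposition \ref{prop:loops}. Then apply Lemma \ref{lem:radial} at $x$ and at $y$.
\end{proof}

\subsection{Lower bound on the diagonal}

\begin{proposition}\label{prop:diag}
For all $x\in\T$, we have $\p_t(x,x)\ge t^{-1+32\eta}$.
\end{proposition}

\begin{proof}
Take $\tau=t^{1-7\eta}$. By (A1) and \eqref{mrange}, $\Theta_n(x)\le t^{2\eta}\tau<\Theta_{j_0}(x)$. Let $j\in(j_0,n]$ be the least level with $\Theta_j(x)\le t^{2\eta}\tau$, and let $v=v_j(x)$. There is $r\in(r_j,r_{j-1}]$ with $m(x,r)>t^{2\eta}\tau$. So (A2) gives $t^{3\eta}\tau\le m(v)\le t^\eta\tau$. In particular $v$ is light and $K_j(x)=\Gamma_v$.

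Pick $y\in\Gamma_v$, and put $D=B(y,\epsilon r_v)\subset\A_v$ and $t_1=t^{-5\eta}\tau$. By Lemma \ref{lem:radial} and \eqref{travel},
\[
P_x(H_y\le t_1)\ge\ell^{-3C}\ge t^\eta .
\]
By (A4) and (A3), $M(D)\le\tau$ and $M(B(y,\epsilon r_v/2))\ge t^{4\eta}\tau$. For $y'\in\overline{B(y,\rho)}$, \eqref{kac} and \eqref{occ} then give
\[
E_{y'}[\min(T_D,t_1)]\ge E_{y'}T_D-\frac{E_{y'}T_D^2}{t_1}\ge ct^{4\eta}\tau-C\ell^2t^{5\eta}\tau\ge t^{5\eta}\tau .
\]
By the strong Markov property, $\int_0^{2t_1}P_x(\LB_s\in D)\,ds\ge t^{6\eta}\tau\ge2t$. Hence there is $s\ge t$ with $P_x(\LB_s\in D)\ge t/(2t_1)=t^{12\eta}/2$. By monotonicity and Cauchy--Schwarz,
\[
\p_t(x,x)\ge\p_{2s}(x,x)\ge\int_D\p_s(x,z)^2M(dz)\ge\frac{P_x(\LB_s\in D)^2}{M(D)}\ge\frac{t^{24\eta}}{4\tau}\ge t^{-1+32\eta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}

Let $s\in[t/2,t]$ and $|y'-y|\le\rho$. Since $\rho^{\alpha/4}=t^4$, Lemma \ref{lem:holder} and Proposition \ref{prop:diag} give $\p_s(y',y)\ge\p_t(y,y)-Ct\ge t^{-1+33\eta}$. By the strong Markov property at $H_y$ and the continuity of $\p$,
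\begin{equation}\label{last}
\p_t(x,y)\ge t^{-1+33\eta}\,P_x(H_y\le t/2).
\end{equation}
Write again $\Theta=\Theta(x,y)$ and $I=(\Theta/t)^{1/(d-1)}$.

\paragraph{Case $\Theta\le t^{1+6\eta}$.} Take $\tau=t^{1+4\eta}$. Proposition \ref{prop:chain} gives $\Nt(x,y)\le C$, and $Ct^{-3\eta}\tau\le t/2$. By \eqref{travel} and \eqref{last}, $\p_t(x,y)\ge t^{-1+34\eta}$.

\paragraph{Case $\Theta>t^{1+6\eta}$.} Here $I\ge t^{6\eta}$, so $1+I\le2t^{-6\eta}I$. Take $\tau=t^{1+20\eta}/(1+I)$. By (A1) we have $I\le t^{-1-\eta}$, so $\tau\ge t^3$. Since $\Theta/\tau\le t^{-20\eta}(1+I)^d$ and $d>2$, Proposition \ref{prop:chain} gives
\[
\Nt(x,y)\le N:=2t^{-16\eta}(1+I).
\]
Now $Nt^{-3\eta}\tau=2t^{1+\eta}\le t/2$ and $3N\log\ell\le t^{-23\eta}I$. By \eqref{travel} and \eqref{last},
\[
\p_t(x,y)\ge t^{-1+33\eta}\exp(-t^{-23\eta}I).
\]
This completes the proof. \qed

\subsection{Bounds in terms of the Euclidean distance}

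\begin{corollary}\label{cor:euclid}
For each $\eta>0$ there is almost surely a $t_0>0$ such that for all $t\le t_0$ and $x,y\in\T$,
\[
t^{-1+\eta}\exp\Big(-t^{-\eta}\Big(\frac{|x-y|^\alpha}t\Big)^{\frac1{d-1}}\Big)\le\p_t(x,y)\le
t^{-1-\eta}\exp\Big(-t^{\eta}\Big(\frac{|x-y|^\beta}t\Big)^{\frac1{d-1}}\Big).
\]
For every field \eqref{cov}, this statement becomes false if $\alpha$ is increased or $\beta$ is decreased.
\end{corollary}

\begin{proof}
If $|x-y|\ge t^\chi$, then \eqref{mrange} gives $t^{\eta'}|x-y|^\beta\le\Theta(x,y)\le t^{-\eta'}|x-y|^\alpha$ for any fixed $\eta'>0$ and small $t$. If $|x-y|<t^\chi$, then $\Theta(x,y)$, $|x-y|^\alpha$ and $|x-y|^\beta$ are all at most $t^3$, so for small $\eta$ all the exponential factors tend to $1$. In both cases the bounds follow from \eqref{main} with a smaller $\eta$.

For the last assertion, let $0<|a|<2$. The chaos $e^{aX-\frac{a^2}2\E[X^2]}dx$ is a nonzero measure without atoms. It is carried by the points $x$ at which $X_r(x)/\log(1/r)\to a$; see \cite{Kah,RV}. Indeed, under the rooted measure the field is shifted by $a\Cov(X(x),X(\cdot))$, while $X_r(x)=o(\log(1/r))$ almost surely at a fixed point.

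By Egorov's theorem the convergence is uniform on a set of positive measure. This set is infinite, so it contains pairs $x\ne y$ with $|x-y|\to0$. Along them, $\Theta(x,y)=|x-y|^{\gamma(Q-a)+o(1)}$. Taking $t=|x-y|^{2\beta}$ in \eqref{main}, we obtain
\[
-\log\p_t(x,y)=t^{o(1)}\big(|x-y|^{\gamma(Q-a)}/t\big)^{1/(d-1)} .
\]
Finally, $\gamma(Q-a)$ tends to $\alpha$ as $a\uparrow2$ and to $\beta$ as $a\downarrow-2$.
\end{proof}

\appendix
\section{An auxiliary result}

\begin{lemma}\label{lem:bm}
Let $\theta\in(0,1/4]$ and $D=\A(z,r,R)$. Assume that $|x-z|$ and $|y-z|$ lie in $[(1+\theta)r,(1-\theta)R]$, and that $\rho\le\theta r/4$. Then planar Brownian motion started at $x$ hits $\overline{B(y,\rho)}$ before leaving $D$ with probability at least $c(\theta)/\log^2(R/\rho)$. The same holds if $D=B(z,R)$, $x,y\in\overline{B(z,(1-\theta)R)}$ and $\rho\le\theta R/4$.
\end{lemma}

\begin{proof}
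Let $s=|y-z|$. Since $\log|\cdot-z|$ is harmonic in $D$, the motion reaches $\partial B(z,s)$ before leaving $D$ with probability at least $\log(1+\theta)/\log(R/r)$. From there it reaches $\overline{B(y,\theta s/4)}$ before leaving $\A(z,(1-\theta/2)s,(1+\theta/2)s)\subset D$ with probability at least $c(\theta)$, by scaling. It then hits $\overline{B(y,\rho)}$ before leaving $B(y,\theta s/2)$ with probability at least $\log2/\log(R/\rho)$. The strong Markov property gives the claim.

In the case of a disc, the motion reaches $\overline{B(y,\theta R/4)}$ before leaving $D$ with probability at least $c(\theta)$, and the last step is the same.
\end{proof}

\end{document}
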